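# A black Brownian motion in a Polish group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tsirelson proved in 1998 that Brownian motions in the unitary group, and in commutative Polish groups, are linearizable. The case of a general Polish group was left open. We construct a Brownian motion whose noise is black, in a Polish group with a bi-invariant metric. We also characterize the noises of Brownian motions in Polish groups.

**Contents.** Introduction. 1. The easy direction. 2. The difficult direction: from a semigroup to a group. 3. The example: sparse random sets. References.

## Introduction

A *Brownian motion* in a Polish group $G$ is a random continuous path $(X_t)_{t\ge0}$, with $X_0=1$, whose increments $X_s^{-1}X_t$ are stationary and independent over non-overlapping intervals. The increments inside $[s,t]$ generate a σ-field $\mathcal F_{s,t}$, and these σ-fields form the *noise* of $X$. The motion is *linearizable* if the same σ-fields are generated by the increments of at most countably many independent real Brownian motions.

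Linearizability holds in Lie groups [It] and in diffeomorphism groups [Ba]. Tsirelson [T98] proved it for commutative Polish groups, and for the unitary group of a separable Hilbert space with the strong topology. Does it hold in every Polish group? The question goes back to [T98] (see also [T04]) and, to my knowledge, has remained open.

The opposite extreme is a *black* noise, which has no nonzero additive functional of mean zero. The first one is due to Tsirelson and Vershik [TV]. Later examples come from coalescing and sticky flows [T04, LR], percolation [SS] and the directed landscape [HP, GGH]. None of these was obtained from a group-valued motion.

**Theorem 1.** There exist a Polish group with a compatible bi-invariant metric, and a Brownian motion in it, whose noise is black. In particular, this motion is not linearizable.

Every Polish group embeds into the homeomorphism group of the Hilbert cube $Q$ [Us], and hence into the group of linear isometries of $C(Q)$ with the strong topology. So there is a black stochastic flow of homeomorphisms of $Q$, and the unitary theorem of [T98] fails for separable Banach spaces. Homeomorphisms of finite-dimensional manifolds are not treated here.

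The group is supplied by the next result. A *splicing semigroup* (Sect. 1b) consists of trajectories that can be cut and concatenated continuously.

**Theorem 2.** For a family of σ-fields $(\mathcal F_{s,t})_{0\le s\le t}$, these three properties are equivalent:

(a) it is the noise of a Brownian motion in a Polish group;

(b) it is the noise of a Brownian motion in a Polish group with a compatible bi-invariant metric;

(c) it is the noise of a flow in a splicing semigroup.

A motion as in Theorem 1 must be rougher than a Brownian motion in a compact Lie group.

**Theorem 3.** Let $X$ be a Brownian motion in a Polish group with a compatible bi-invariant metric $d\le1$. If $\liminf_{h\to0}h^{-1}\mathbb E\,d(1,X_h)^2<\infty$, then the noise of $X$ is classical.

Our starting point is Tsirelson's solution of Feldman's problem [T11]. There, each cell of the $n$-th partition is selected with probability $p_n$, where $\sum p_n<1$. This sparse set still meets a spectral set occupying $c_n$ cells, provided that $(1-p_n)^{c_n}\to0$. We turn this test into a construction. The numbers $p_n,c_n$ are fixed first. The noise is then built scale by scale, so that the sparse sets erase all information in the limit, while finitely many cuts always act continuously. The first property gives blackness, and the second gives the group.

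Building a noise as an inverse limit of nonlinear filters is an idea of [TV]. The group construction borrows from Graev's metrics [Gr], reduced paths [HL], and the use of surfaces for equations in free groups [Cu].

In Theorem 2, (b) ⟹ (a) needs no proof. Section 1 proves (a) ⟹ (c) and Theorem 3. Section 2 proves (c) ⟹ (b). Section 3 constructs a black noise satisfying (c), which gives Theorem 1.

## 1. The easy direction

### 1a. Preliminaries

All σ-fields contain the null sets, and $L_2$ spaces are real. In every noise below, $\mathcal F_{r,s}$ and $\mathcal F_{s,t}$ are independent and generate $\mathcal F_{r,t}$.

For a locally finite union $E$ of intervals, let $Q_E$ be the conditional expectation given the σ-fields of these intervals. For $f\in L_2$, let $f^E$ be the value of $f$ after the noise on $E$ is replaced with an independent copy. Then
$$\mathbb E(ff^E)=\|Q_{E^c}f\|^2.\tag{1a1}$$

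The *first chaos* on $[0,T]$ consists of all $\xi\in L_2(\mathcal F_{0,T})$ such that $\xi=\sum_{J\in b}Q_J\xi$ for every finite partition $b$ of $[0,T]$ into intervals. Such $\xi$ has mean zero. The noise is *classical* if the first chaos generates $\mathcal F_{0,T}$ for every $T$. It is *black* if $\mathcal F_{0,1}$ is nontrivial and the first chaos is $\{0\}$ for every $T$. A linearizable motion has a classical noise, so its noise is not black.

### 1b. Proof that (a) implies (c)

**1b1 Definition.** A *splicing semigroup* is a Polish topological monoid $S$ with a continuous homomorphism $a\mapsto|a|$ into $([0,\infty),+)$, called length, that has the following property. For $a\in S$ and $s\in[0,|a|]$ there is exactly one factorization $a=a'a''$ with $|a'|=s$, and $a',a''$ are continuous in $(a,s)$.

Only the unit has length zero. For $0\le s\le t\le|a|$, write $a[s,t]$ for the factor of $a$ between the cuts $s$ and $t$. It is continuous in $(a,s,t)$.

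A *flow* in $S$ is a family of random elements $Z_{s,t}$, for $0\le s\le t$, such that:

- $|Z_{s,t}|=t-s$ and $Z_{r,t}=Z_{r,s}Z_{s,t}$ identically;
- elements over non-overlapping intervals are independent;
- the law of $Z_{s,t}$ depends only on $t-s$.

Its noise is $\mathcal F_{s,t}=\sigma(Z_{s,t})$.

Let $X$ be a Brownian motion in $G$. Let $S$ consist of the pairs $(t,\gamma)$, where $\gamma:[0,\infty)\to G$ is continuous, $\gamma(0)=1$, and $\gamma$ is constant on $[t,\infty)$. This is a closed subset of $[0,\infty)\times C([0,\infty),G)$, with the compact-open topology. Put $|(t,\gamma)|=t$ and
$$(s,\gamma)(t,\delta)=\big(s+t,\ u\mapsto\gamma(u)\,\delta((u-s)_+)\big).$$
Cutting $\gamma$ at $s$ gives the paths $\gamma(\min(u,s))$ and $\gamma(s)^{-1}\gamma(s+u)$. These operations are continuous, so $S$ is a splicing semigroup. The elements
$$Z_{s,t}=\big(t-s,\ u\mapsto X_s^{-1}X_{\min(s+u,t)}\big)$$
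form a flow with the same noise as $X$.

### 1c. Proving Theorem 3

For a finite partition $b$ of $[0,T]$ into intervals, put $K_b=\sum_{J\in b}(1-Q_{J^c})$ on $L_2(\mathcal F_{0,T})$. These operators commute and increase under refinement.

We use the following theorem from [T11, subsection "Classicality via spectrum"]: *if $K=\sup_bK_b$, viewed as a function on the joint spectrum, is finite almost everywhere, then the first chaos generates $\mathcal F_{0,T}$.* By monotone convergence, it is enough to show that $\sup_b\langle K_bf,f\rangle<\infty$ for all $f$ in a total set.

Take $f=\varphi(X_{t_1},\dots,X_{t_m})$, where $t_i\le T$ and $|\varphi(x)-\varphi(y)|\le\max_id(x_i,y_i)$. These functions are total. By (1a1),
$$I(J):=\langle(1-Q_{J^c})f,f\rangle=\tfrac12\mathbb E(f-f^J)^2.$$
The function $I$ is monotone, subadditive and at most $\|f\|^2$.

Suppose that $J$ has length $h$ and has no $t_i$ in its interior. By bi-invariance, resampling $J$ moves each $X_{t_i}$ by at most the distance between the old and new increments over $J$. Hence $I(J)\le2\mathbb E\,d(1,X_h)^2$.

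Cover $[0,T]$ by a grid of mesh $h$, smaller than every interval of $b$. Each cell meets at most two intervals of $b$, so
$$\langle K_bf,f\rangle\le2m\|f\|^2+4(T/h+1)\,\mathbb E\,d(1,X_h)^2.$$
The lower limit as $h\to0$ is finite and does not depend on $b$. ∎

## 2. The difficult direction: from a semigroup to a group

### 2a. Preliminaries: words

Let $S$ be a splicing semigroup. Let $\Gamma$ be the group with generating set $S$ and relations $a\cdot b=ab$.

A *word* is a sequence of letters $a_1^{\varepsilon_1}\dots a_m^{\varepsilon_m}$, with $a_i\in S$ and $\varepsilon_i=\pm1$. Its *shape* is $(\varepsilon_1,\dots,\varepsilon_m)$. Words of one shape are topologized as $S^m$. A word is *trivial* if it equals $1$ in $\Gamma$.

A *subdivision* is obtained by finitely many replacements of $a$ by $a'\cdot a''$, or of $a^{-1}$ by $a''^{-1}\cdot a'^{-1}$, where $a=a'a''$, followed by erasing the letters of length zero.

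**2a1 Lemma.** A word is trivial if and only if some subdivision of it is trivial in the free group on $S\setminus\{1\}$. In particular, $S\to\Gamma$ is injective.

*Proof.* Subdivision preserves the value in $\Gamma$, which gives one implication.

Conversely, a trivial word is joined to the empty word by a finite chain of moves of two kinds. The first inserts or deletes $aa^{-1}$ or $a^{-1}a$. The second exchanges $a\cdot b$ and $ab$. Define the height after $k$ letters as $\sum_{i\le k}\varepsilon_i|a_i|$. A move does not change the heights of the letters it leaves untouched.

Only finitely many heights occur at ends of letters in the chain. Cut every letter of every word wherever it passes one of these heights. A move of the second kind now changes nothing. A move of the first kind inserts or deletes a freely trivial word. So the subdivided original word is freely trivial.

Finally, if $ab^{-1}$ is trivial, then $a$ and $b$ subdivide into the same positive word, so $a=b$. ∎

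### 2b. An embedding

**2b1 Proposition.** Let $A_1\subset A_2\subset\dots$ be nonempty compact subsets of $S$, with union $A$. There exist a Polish group $G$ with a compatible bi-invariant metric and an injective map $\iota:A\to G$, continuous on each $A_j$, such that $\iota(ab)=\iota(a)\iota(b)$ whenever $a,b,ab\in A$.

*Proof that (c) implies (b), given 2b1.* Choose increasing compact sets $A_j$ with $\mathbb P(Z_{0,j}\notin A_j)\le2^{-j}$. Add to $A_j$ all factors $a[s,t]$ of its elements. It stays compact.

Almost surely $Z_{0,j}\in A_j$ for all large $j$. Since $Z_{s,t}=Z_{0,j}[s,t]$, the path $X_t=\iota(Z_{0,t})$ is continuous, and $X_s^{-1}X_t=\iota(Z_{s,t})$. Thus $X$ is a Brownian motion. The map $\iota$ is a homeomorphism on each $A_j$, hence a Borel isomorphism onto its image. So $X$ and $Z$ have the same noise. ∎

Call a tuple of words $(v_1,\dots,v_n)$ *planar* if the product of their conjugacy classes in $\Gamma$ contains $1$. The order of the words does not matter, because conjugation-invariant sets commute. Proposition 2b1 will follow from the next statement.

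**2b2 Proposition.** Among the tuples of words of given shapes, the planar tuples form a closed set.

The difficulty is that nothing bounds the conjugating elements.

### 2c. Proving Proposition 2b2

**2c1 Lemma.** The trivial words of a given shape form a closed set.

*Proof.* Let $a_1^{\varepsilon_1}\dots a_m^{\varepsilon_m}$ be trivial. A freely trivial subdivision traces a closed walk in the Cayley tree of the free group. Each original letter traces a directed geodesic, forwards or backwards, possibly a single point.

The union of these geodesics is a finite tree. Its leaves are among their endpoints, of which there are at most $m$. So the endpoints and the branch vertices divide the tree into fewer than $2m$ arcs. Every arc lies in one of the geodesics. It is therefore consistently directed, and the product of its edge labels is a factor of some $a_i$.

Introduce one symbol for each arc. We obtain positive words $u_1,\dots,u_m$ in fewer than $2m$ symbols, none repeating a symbol, such that:

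- $u_1^{\varepsilon_1}\dots u_m^{\varepsilon_m}$ is freely trivial;
- substituting a suitable factor $a_i[s,t]$ for each symbol turns every $u_k$ into $a_k$.

There are finitely many patterns $(u_1,\dots,u_m)$. Given a convergent sequence of trivial words, pass to a subsequence on which the pattern and the index $i$ of each symbol are constant, and all the cuts $s,t$ converge. The substituted factors then converge. The limit word is obtained by substitution into the same pattern, so it is trivial. ∎

A *rotation* of a word is obtained by cutting one letter in two and moving everything before the cut to the end. It is conjugate to the original word.

**2c2 Lemma.** If $(v_1,\dots,v_n)$ is planar and $n\ge2$, then there are $i\ne j$ and rotations $v_i',v_j'$ such that the tuple stays planar when $v_i,v_j$ are replaced by the single word $v_i'v_j'$.

*Proof.* A trivial $v_i$ can be merged with any other word. So assume that no $v_i$ is trivial.

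*The surface.* Choose words $g_i$, each containing a letter of positive length, such that $\prod_ig_iv_ig_i^{-1}$ is trivial. Write this word around the boundary of a round disc $D$, giving each letter an arc of its own length. Glue the arc of $g_i$ to the arc of $g_i^{-1}$ by matching corresponding points. Call these arcs *seams*, and denote the matching by $\sigma$. The result is a sphere $\Sigma$ with $n$ holes, whose boundaries read $v_1,\dots,v_n$.

Paths in the graph $\partial D/\sigma$ read elements of $\Gamma$. The surface $\Sigma$ arises from this graph by attaching a disc along a loop that reads $1$. Hence reading extends to a homomorphism on the fundamental groupoid of $\Sigma$, with base points in the graph.

*The chords.* Take a freely trivial subdivision of the whole word, and let $F\subset\partial D$ be the finite set of ends of its letters. Free cancellation pairs its letters without crossings, each $a$ with an $a^{-1}$, and the subword between paired letters is freely trivial. Join corresponding interior points of paired letters by chords. These chords are disjoint, and each reads $1$. They define a piecewise isometric involution $\chi$ of $\partial D\setminus F$.

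*The leaves.* Let $H\subset\partial D$ be the union of the arcs of the $v_i$. Start at $x_0\in H\setminus F$. If $\chi x_k\in H$, stop. Otherwise put $x_{k+1}=\sigma\chi x_k$. Call $x_0$ singular if this procedure runs into $F$. The procedure is reversible, so each point of $F$ is reached from at most one $x_0$. There are thus finitely many singular points.

Let $I$ be a component of $H$ after removal of $F$ and the singular points. As $x_0$ runs over $I$, the point $x_k$ runs over an interval $I_k$ of the same length, inside one letter of the subdivision. The intervals $I_k$ are pairwise disjoint. Indeed, tracing a common point backwards would put a point of $I$ on a seam. Since $\partial D$ has finite length, the procedure stops, at the same step for all of $I$.

The chords traversed from $x_0$ form a simple arc in $\Sigma$ with both ends on the holes. Call it a *leaf*. Leaves read $1$, and distinct leaves are disjoint. They pair the finitely many components $I$. Paired components carry the same element of $S$ with opposite signs, because $\chi$ and $\sigma$ each preserve the element and reverse the sign.

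*Conclusion.* Suppose that every leaf starting on the first hole ends there. Disjoint arcs in a sphere with a disc removed induce a non-crossing pairing on its boundary. So a subdivision of $v_1$ is freely trivial, contrary to our assumption.

Therefore some leaf joins two different holes $i,j$. Cut $\Sigma$ along it. We get a sphere with $n-1$ holes. The new boundary reads $v_i'v_j'$, with rotations at the ends of the leaf, and the other boundaries are unchanged. Suitably based boundary loops of a sphere with holes have product $1$. Hence the new tuple is planar. ∎

*Proof of Proposition 2b2.* Use induction on $n$, starting from 2c1. Apply 2c2 to each member of a convergent sequence of planar tuples. Along a subsequence, the indices $i,j$ and the indices of the two cut letters are constant, and the two cuts converge. The merged tuples then have fixed shapes and converge. Their limit is planar by the induction hypothesis. Since rotations are conjugates, the limit of the original tuples is planar too. ∎

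### 2d. Proving Proposition 2b1

Fix a metric $\rho$ on $S$. Let $V(j,\delta)\subset\Gamma$ consist of all conjugates of elements $ab^{-1}$ with $a,b\in A_j$ and $\rho(a,b)\le\delta$. This set is symmetric, conjugation-invariant, and contains $1$.

**2d1 Lemma.** Let $C\subset S\times S$ be compact and disjoint from the diagonal. There are numbers $\delta_{j,i}>0$ $(j,i\ge1)$, decreasing in $i$, such that no finite product of sets $V(j,\delta_{j,i})$ with distinct index pairs contains an element $ab^{-1}$ with $(a,b)\in C$.

*Proof.* Enumerate the pairs $(j,i)$ so that $(j,i)$ precedes $(j,i+1)$, and choose the numbers in this order. The empty product has the required property by 2a1.

Suppose that no positive number works at the $n$-th step. Then there is a sequence of planar tuples
$$(ba^{-1},\ a_1b_1^{-1},\dots,a_nb_n^{-1})$$
in which $(a,b)\in C$, the pairs $(a_k,b_k)$ for $k<n$ obey the constraints already chosen, and $\rho(a_n,b_n)\to0$. All letters lie in fixed compact sets. By 2b2, a limit tuple is planar, and its last word is trivial. This contradicts the previous step. ∎

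Define $\|g\|_C$ as the infimum of $1$ and all the sums $\sum_k1/i_k$, taken over factorizations
$$g=g_1\cdots g_n,\qquad g_k\in V(j_k,\delta_{j_k,i_k}).$$
This function is symmetric, subadditive and conjugation-invariant, and $\|1\|_C=0$. Also,
$$\|ab^{-1}\|_C\le1/i\quad\text{if }a,b\in A_j,\ \rho(a,b)\le\delta_{j,i}.\tag{2d2}$$
We claim that
$$\|ab^{-1}\|_C=1\quad\text{if }(a,b)\in C.\tag{2d3}$$
Suppose that a factorization has sum less than $1$. For each $j$, list the numbers $i_k$ with $j_k=j$ in increasing order. The $r$-th of them exceeds $r$, so the corresponding factor lies in $V(j,\delta_{j,r})$. Thus $ab^{-1}$ lies in a product excluded by 2d1. This proves (2d3).

Now put
$$C_m=\{(a,b)\in A_m\times A_m:\rho(a,b)\ge1/m\},\qquad d(g,h)=\sum_m2^{-m}\|gh^{-1}\|_{C_m}.$$
This is a bi-invariant pseudometric on $\Gamma$. By (2d2), each map $A_j\to(\Gamma,d)$ is continuous. By (2d3), distinct points of $A$ are at positive distance.

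The subgroup generated by $A$ is separable. Divide it by the normal subgroup of elements at distance zero from $1$, and complete. By bi-invariance, the group operations extend to the completion. This is the required group $G$. Proposition 2b1 and Theorem 2 are proved. ∎

## 3. The example: sparse random sets

### 3a. Preliminaries: a nonlinear filter

Let $\mathcal W$ be the space of continuous paths $w:\mathbb R\to\mathbb R$ with $w(0)=0$, under locally uniform convergence. Shifts act by $(\theta_uw)(t)=w(t+u)-w(u)$. For an integer $c\ge1$ and $\ell>0$, define
$$(\Phi_{c,\ell}w)(t)=\frac{\kappa_c}{\sqrt\ell}\int_0^t\sin\Big(\sqrt{c/\ell}\,\big(w(s)-w(s-\ell)\big)\Big)\,ds,\qquad\kappa_c=\frac{\sqrt c}{1-e^{-c}}.$$
The map $\Phi=\Phi_{c,\ell}$ is continuous, commutes with shifts, and fixes $0$. Its values are Lipschitz paths with constant $\kappa_c/\sqrt\ell$. It is local:
$$w-w'\text{ constant on }(s,t)\quad\Longrightarrow\quad\Phi w-\Phi w'\text{ constant on }(s+\ell,t).\tag{3a1}$$

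Write $\mathrm{TV}$ for total variation on $\mathbb R$. Since $\int|v(s)-v(s-\ell)|\,ds\le\ell\,\mathrm{TV}(v)$ and $\kappa_c\sqrt c\le2c$, we have
$$\mathrm{TV}(\Phi w-\Phi w')\le2c\,\mathrm{TV}(w-w').\tag{3a2}$$
The constant does not depend on $\ell$. This lets us choose the sensitivity $c$ first and the scale $\ell$ afterwards.

### 3b. A tower of filters

For $n\ge1$ put $p_n=3^{-n}$ and $c_n=4^n$. Then
$$\sum_np_n<1,\qquad\eta_n:=3c_n(1-p_n/2)^{c_n-1}\to0.\tag{3b1}$$
The scales $\ell_n$ will be chosen in Sect. 3e, subject to
$$\ell_{n+1}\le\ell_n/2,\qquad(2c_1)\cdots(2c_n)\sqrt{\ell_n}\le1/n.\tag{3b2}$$
Put $\Phi_n=\Phi_{c_n,\ell_n}$, $\lambda_n=\kappa_{c_n}/\sqrt{\ell_n}$ and $r_n=\sum_{k\ge n}\ell_k\le2\ell_n$.

Let $\Lambda$ be the compact space of sequences $\omega=(w_1,w_2,\dots)$ in $\mathcal W$ such that each $w_n$ is $\lambda_n$-Lipschitz. The set
$$\Omega=\{\omega\in\Lambda:w_n=\Phi_nw_{n+1}\text{ for all }n\}$$
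is compact, shift-invariant, and contains $0$.

Let $R_{s,t}(\omega)$ be the collection, over all $n$, of the increments of $w_n$ inside $(s+r_n,t)$. Say that $\omega,\omega'$ *agree on* $(s,t)$ if $R_{s,t}(\omega)=R_{s,t}(\omega')$. This is a closed condition on $(s,t,\omega,\omega')$.

**3b3 Lemma.** Let $-\infty=u_0<u_1\le\dots\le u_m<u_{m+1}=\infty$ and $\omega^0,\dots,\omega^m\in\Omega$. Exactly one point of $\Omega$ agrees with $\omega^i$ on $(u_i,u_{i+1})$ for every $i$. This point, the *splice*, depends continuously on the $u_i$ and the $\omega^i$.

*Proof.* For existence, fix $N$ and form the path whose increments on $(u_i,u_{i+1})$ are those of $w_N^i$. Apply $\Phi_{N-1},\dots,\Phi_1$ in turn. By (3a1), the resulting $N$ paths have the required increments. A limit point as $N\to\infty$ is a splice.

Let $(z_n)$ and $(z_n')$ be two splices. The difference $z_N-z_N'$ varies only on the intervals $[u_i,u_i+r_N]$. Hence
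$$\mathrm{TV}(z_N-z_N')\le2m\lambda_Nr_N\le4m(2c_N)\sqrt{\ell_N}.$$
By (3a2) and (3b2), $\mathrm{TV}(z_n-z_n')\le4m/N$ for all $N\ge n$. So $z_n=z_n'$.

The splice has a closed graph and takes values in a compact space, so it is continuous. ∎

Let $S$ consist of the pairs $(t,\omega)\in[0,\infty)\times\Omega$ such that $\omega$ agrees with $0$ on $(-\infty,0)$ and on $(t,\infty)$. This is a closed set. Put $|(t,\omega)|=t$, and let $(s,\omega)(t,\omega')$ be the pair formed by $s+t$ and the splice of $\omega,\theta_{-s}\omega'$ at $s$. Uniqueness in 3b3 shows that this product is associative, with unit $(0,0)$.

The factors of $(t,\omega)$ at $s$ exist and are unique. The first is given by the splice of $\omega,0$ at $s$. The second is given by $\theta_s$ applied to the splice of $0,\omega$ at $s$. All these operations are continuous, so $S$ is a splicing semigroup.

For real $s\le t$ and $\omega\in\Omega$, let $Z_{s,t}(\omega)\in S$ be the pair formed by $t-s$ and the splice of $0,\theta_s\omega,0$ at $0$ and $t-s$. By 3b3, $Z_{r,t}=Z_{r,s}Z_{s,t}$.

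The continuous maps $Z_{s,t}$ and $R_{s,t}$ have the same fibres on the compact space $\Omega$. They therefore generate the same σ-field. The values $Z_J(\omega)$, over the cells $J$ of any grid on $\mathbb R$, determine $\omega$.

### 3c. Blackness via sparse sets

Divide $\mathbb R$ into cells of length $\ell_n/c_n$. Select each cell independently with probability $p_n$, and let $E_n$ be the union of the selected cells. As in [T11], this selection is independent of the noise.

**3c1 Proposition.** There are scales $\ell_n$ satisfying (3b2), and a shift-invariant probability measure $P$ on $\Omega$, such that:

(i) the $Z_{s,t}$ are independent over non-overlapping intervals;

(ii) $P$ is not a point mass;

(iii) $\mathbb E\|Q_{E_n^c}f\|^2\to0$ for every $f\in L_2(P)$ of mean zero, the expectation being over $E_n$.

*Proof of Theorem 1, given 3c1.* By (i) and shift invariance, $Z$ is a flow. By (ii), $\mathcal F_{0,1}$ is nontrivial, since its shifts generate the whole σ-field.

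Let $\xi$ belong to the first chaos on $[0,T]$. It is the orthogonal sum of its components over the cells, and $Q_{E_n^c}$ keeps exactly the components over unselected cells. Hence
$$\mathbb E\|Q_{E_n^c}\xi\|^2=(1-p_n)\|\xi\|^2.$$
By (iii), $\xi=0$. So the noise is black, and Theorem 2 gives the group and the Brownian motion. ∎

### 3d. Two limit theorems

Let $W,W'$ be independent two-sided standard Brownian motions. For a random union $E$ of grid cells, independent of them, let $W^E\in\mathcal W$ have the increments of $W'$ on $E$ and those of $W$ elsewhere.

The first lemma shows that a filter is sensitive to a sparse set at its own scale. The second shows that it preserves the effect of resampling at much coarser scales.

**3d1 Lemma.** Fix $c$ and $p$. Let $E$ be formed by selecting cells of length $\ell/c$ independently with probability $p$. As $\ell\to0$, the pair $(\Phi_{c,\ell}W,\Phi_{c,\ell}W^E)$ converges in law to a planar Brownian motion with standard coordinates and correlation
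$$0\le\varrho\le3c(1-p/2)^{c-1}.$$

*Proof.* By scaling, the pair has the law of $t\mapsto\sqrt\ell\,U(t/\ell)$, where $U$ is the pair for $\ell=1$. The path $U$ is Lipschitz. Its increments over the intervals $[k,k+1]$ form a bounded, centred, stationary, 1-dependent sequence. The invariance principle for such sequences [Bi, §20] gives a Brownian limit, with covariance matrix $\lim T^{-1}\operatorname{Cov}U(T)$.

For jointly Gaussian standard variables $Y,Y'$ with correlation $\gamma$,
$$\mathbb E\sin(\sqrt c\,Y)\sin(\sqrt c\,Y')=e^{-c}\sinh(c\gamma).$$
So each limiting variance equals
$$\kappa_c^2\int_{-1}^1e^{-c}\sinh\big(c(1-|s|)\big)\,ds=\kappa_c^2\,\frac{(1-e^{-c})^2}{c}=1.$$

Given $E$, the correlation $\gamma$ of $W(s)-W(s-1)$ and $W^E(s')-W^E(s'-1)$ is the length of $([s-1,s]\cap[s'-1,s'])\setminus E$. It vanishes when $|s-s'|\ge1$. In all cases, $c(1-\gamma)$ is at least the number of selected cells inside $[s-1,s]$. This interval contains at least $c-1$ whole cells. Therefore
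$$0\le\mathbb E\,e^{-c}\sinh(c\gamma)\le\tfrac12(1-p+p/e)^{c-1}\le\tfrac12(1-p/2)^{c-1}.$$
Integrate over $|s-s'|<1$ and use $\kappa_c^2\le3c$. ∎

For the limiting pair $(B,B')$, the Wiener chaos expansion gives
$$0\le\operatorname{Cov}\big(g(B),g(B')\big)\le\varrho\quad\text{for every measurable }g:\mathcal W\to[-1,1].\tag{3d2}$$

**3d3 Lemma.** Fix $c$ and a random union $E$ of cells of a fixed grid. As $\ell\to0$, the pair $(\Phi_{c,\ell}W,\Phi_{c,\ell}W^E)$ converges in law to $(W,W^E)$.

*Proof.* By 3d1 and independence, $(\Phi W,\Phi W')$ converges in law to $(W,W')$. Let $V$ have the increments of $\Phi W'$ on $E$ and those of $\Phi W$ elsewhere. Then $(\Phi W,V)$ converges in law to $(W,W^E)$.

By (3a1), the derivatives of $V$ and $\Phi(W^E)$ coincide except within distance $\ell$ to the right of a grid point. Each grid point contributes at most $2\kappa_c\sqrt\ell$ to the difference of these paths. So the difference tends to zero locally uniformly. ∎

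### 3e. Proving Proposition 3c1

Fix continuous functions $g_1,g_2,\ldots:\mathcal W\to[-1,1]$ that are total in $L_2$ of every Borel probability measure on $\mathcal W$. One may take the sines and cosines of rational linear combinations of values at rational times.

Once $\ell_1,\dots,\ell_N$ are chosen, define $\Psi^N:\mathcal W\to\Lambda$ by
$$\Psi_k^Nw=\Phi_k\cdots\Phi_Nw\quad(k\le N),\qquad\Psi_k^Nw=0\quad(k>N).$$

*Choosing the scales.* We choose $\ell_N$ inductively so that (3b2) holds, together with
$$\big|\mathbb E\exp\big(\mathrm i\,(\Psi_1^NW)(1)\big)\big|<0.7,\tag{3e1}$$
$$\operatorname{Cov}\big(g_j(\Psi_k^NW),\,g_j(\Psi_k^NW^{E_n})\big)<\eta_n+1/n\qquad(j,k\le n\le N).\tag{3e2}$$
Suppose that the earlier scales are fixed, and let $\ell_N\to0$. The maps $\Phi_1,\dots,\Phi_{N-1}$ are fixed and continuous.

For $n=N$, the left side of (3e2) has a limit at most $\eta_N$, by 3d1 and (3d2). For $n<N$, it converges to its value at stage $N-1$, by 3d3. The left side of (3e1) likewise converges to its previous value, or to $e^{-1/2}<0.7$ if $N=1$. There are finitely many strict inequalities, so every sufficiently small $\ell_N$ works.

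*The measure.* Let $P$ be the weak limit of the laws of $\Psi^NW$ along some subsequence. It is shift-invariant. It is concentrated on $\Omega$, since the maps $\Phi_n$ are continuous.

By (3a1), $R_{s,t}(\Psi^NW)$ depends only on the increments of $W$ in $(s,t)$. Independence of continuous functions survives weak limits, which gives (i). Inequality (3e1) shows that $w_1(1)$ is not $P$-almost surely constant, which gives (ii).

*The sparse sets.* Fix $n$. Along a further subsequence,
$$(E_n,\ \Psi^NW,\ \Psi^NW',\ \Psi^NW^{E_n})$$
converges in law, in a compact space, to some $(E_n,\omega,\omega',\tilde\omega)$. The first three entries are independent, and each of the last three has law $P$.

Agreement is a closed condition. So $\tilde\omega$ agrees with $\omega'$ on every selected cell and with $\omega$ on every other cell. By Sect. 3b, $\tilde\omega$ is exactly $\omega$ resampled on $E_n$.

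Let $f=g_j(w_k)-\int g_j(w_k)\,dP$. For $n\ge\max(j,k)$, formulas (1a1) and (3e2) give
$$\mathbb E\|Q_{E_n^c}f\|^2=\mathbb E\,f(\omega)f(\tilde\omega)\le\eta_n+1/n.$$
This tends to zero by (3b1).

The σ-fields $\sigma(w_k)$ increase to the whole σ-field of $\Omega$. Hence these functions $f$ are total among the functions of mean zero. The seminorms $f\mapsto(\mathbb E\|Q_{E_n^c}f\|^2)^{1/2}$ are bounded by the $L_2$ norm, so (iii) follows. This proves Proposition 3c1, and with it Theorem 1. ∎

## References

[Ba] P. Baxendale, *Brownian motions in the diffeomorphism group I*, Compositio Math. 53 (1984).

[Bi] P. Billingsley, *Convergence of probability measures*, Wiley, 1968.

[Cu] M. Culler, *Using surfaces to solve equations in free groups*, Topology 20 (1981).

[GGH] S. Ganguly, V. Ginsburg, Z. Himwich, *Temperature chaos in directed polymers*, arXiv:2607.18194.

[Gr] M. I. Graev, *Free topological groups*, Izv. Akad. Nauk SSSR Ser. Mat. 12 (1948).

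[HL] B. Hambly, T. Lyons, *Uniqueness for the signature of a path of bounded variation and the reduced path group*, Ann. of Math. 171 (2010).

[HP] Z. Himwich, S. Parekh, *The directed landscape is a black noise*, arXiv preprint, 2024.

[It] K. Itô, *Brownian motions in a Lie group*, Proc. Japan Acad. 26 (1950).

[LR] Y. Le Jan, O. Raimond, *Sticky flows on the circle and their noises*, Probab. Theory Related Fields 129 (2004).

[SS] O. Schramm, S. Smirnov, *On the scaling limits of planar percolation* (with an appendix by C. Garban), Ann. Probab. 39 (2011).

[T98] B. Tsirelson, *Unitary Brownian motions are linearizable*, arXiv:math/9806112.

[T04] B. Tsirelson, *Nonclassical stochastic flows and continuous products*, Probab. Surveys 1 (2004).

[T11] B. Tsirelson, *Noise as a Boolean algebra of σ-fields. III. An old question of Jacob Feldman*, arXiv preprint, October 2011. See also *Noise as a Boolean algebra of σ-fields*, Ann. Probab. 42 (2014).

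[TV] B. Tsirelson, A. Vershik, *Examples of nonlinear continuous tensor products of measure spaces and non-Fock factorizations*, Rev. Math. Phys. 10 (1998).

[Us] V. V. Uspenskij, *A universal topological group with a countable base*, Funct. Anal. Appl. 20 (1986).
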